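# The large complex structure limit of a Calabi–Yau threefold is a mixed Tate motive

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the limit motive of a maximal degeneration of Calabi–Yau threefolds is mixed Artin–Tate whenever its limit Hodge structure is Hodge–Tate. This covers every large complex structure limit. For families over $\mathbb Q$, the constant in the limit period matrix is then a rational multiple of $\zeta(3)$. For almost all $p$, the constant in the limit Frobenius matrix is the same rational multiple of $\zeta_p(3)$. This proves the monodromy conjecture and the rationality conjecture of Candelas, de la Ossa and van Straten for these families. For one-parameter families we obtain the same result for fourfolds, and through order four in every dimension. We assume no mirror, no toric structure and no conjecture on algebraic cycles.

## 1. Introduction

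### 1.1 Previous results

Stienstra [St] proposed that the *ordinary limit* of a Calabi–Yau family, built from its Frobenius operators at all primes, is the non-archimedean analogue of the large complex structure limit. The strongest form of this analogy is that both limits are realizations of one mixed Tate motive. It has been studied from three sides.

* **Motives.** Vologodsky [Vo] observed that general conjectures on motives would produce such a motive, and called those conjectures "very far from being proved". He constructed its 1-motive part, which controls the canonical coordinate. Kim and Yang [KY] gave a conditional motivic explanation of $\zeta(3)$. A related conjecture of Green, Griffiths and Kerr is tested on examples in [dSKP].
* **Complex periods.** The monodromy conjecture [vS, §2.7] predicts that the only new constant in the limit periods of a threefold is a rational multiple of $\zeta(3)$. It is known where the periods can be computed explicitly, notably for mirrors of toric complete intersections [Ir].
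* **Frobenius.** Candelas, de la Ossa and van Straten [COS, §4.4] conjectured that the limit Frobenius matrix is governed by a rational multiple of $\zeta_p(3)$. Shapiro [Sh] proved this for the quintic. Beukers and Vlasenko [BV] proved it for two explicit series of toric families. The general geometric statement is recorded as a conjecture in [BLP], where an A-model counterpart is proved.

To my knowledge, nothing beyond the 1-motive part was known for general families.

### 1.2 The limit motive

By a *Calabi–Yau $n$-fold* we mean a smooth projective variety that is geometrically birational to a variety with terminal singularities and torsion canonical class. For $n=3$ this means Kodaira dimension zero. Throughout, $n\ge3$.

Let $C$ be a smooth connected curve over a field $k\subset\mathbb C$, with an étale coordinate $t$ whose only zero is a rational point $0$. A *maximal degeneration* is a smooth projective family $f:X\to C\setminus0$ of Calabi–Yau $n$-folds whose monodromy on $H^n$ at $0$ is unipotent, with logarithm $N$ satisfying $N^n\neq0$.

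Its limit motive $\Psi$ is a Voevodsky motive over $k$ with an operator $N:\Psi\to\Psi(-1)$ (see §2). Its cohomology groups are the limit mixed Hodge structures $H^m_{\lim}$.

**Theorem A.** *Let $f$ be a maximal degeneration.*

1. *Let $n=3$. Then $\Psi$ lies in the thick subcategory generated by Tate twists of motives of curves. It is mixed Artin–Tate if and only if $\mathrm{gr}^W_3H^3_{\lim}=0$, equivalently if and only if $H^3_{\lim}$ is Hodge–Tate.*
2. *Let $n\geq 3$, and let $\pi$ be a relative self-correspondence of $X$ that kills $\mathrm{gr}^W_3H^n_{\lim}$. Then $\pi N^{n-3}:\Psi(n-3)\to\Psi$ factors through a mixed Artin–Tate motive.*

### 1.3 Periods and Frobenius

Let $S$ be a smooth connected $\mathbb Q$-variety with étale coordinates $t_1,\dots,t_r$ whose only common zero is a rational point $0$. Let $f:X\to S\setminus\{t_1\cdots t_r=0\}$ be a smooth projective family of Calabi–Yau $n$-folds with unipotent local monodromy on $H^n$. Unipotence can be arranged by a base change $t_i\mapsto t_i^d$.

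Let $\mathcal H$ be the canonical extension of $H^n_{dR}$. Its fibre $H_0$ at $0$ is a $\mathbb Q$-vector space with a Hodge filtration $F$ and commuting residues $R_1,\dots,R_r$. Assume $(\sum R_i)^n\ne0$. Then $F^nH_0=\mathbb Qe$ is a line. We assume one of the following.

* **(I)** $r=1$, the Picard–Fuchs operator of the holomorphic form has order $n+1$, and some relative correspondence $\pi$ over $\mathbb Q$ fixes the holomorphic form and kills $\mathrm{gr}^W_3H^n_{\lim}$.
* **(II)** $n=3$ and $H_0=\mathbb Q[R_1,\dots,R_r]\,e$.

In (I) one may take $\pi=\mathrm{id}$ if $h^{n-1,1}=1$, since then $\mathrm{gr}^W_3=0$. Averaging supplies $\pi$ when the Picard–Fuchs system is cut out by a finite group of automorphisms. Condition (II) holds at every large complex structure limit of threefolds in Morrison's sense.

Put $V_0=\mathbb Q[R_1,\dots,R_r]\,e$. Let $A=\bigoplus_{j=0}^nA_j\subset\operatorname{End}V_0$ be the graded algebra generated by the $R_i$. There are two limits to compare.

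*The complex limit.* Near $0$ there is a unique trivialization of $\mathcal H$, equal to the identity at $0$, in which $\nabla=d+\sum R_i\,dt_i/t_i$. Let $V_B\subset V_0\otimes\mathbb C$ consist of those $v$ for which the flat section $\exp(-\sum R_i\log t_i)\,v$ is rational.

*The $p$-adic limit.* For almost all $p$, the crystalline Frobenius for the lift $t_i\mapsto t_i^p$ is regular at $0$ (see §5). Its value $\Phi_p$ at $0$ satisfies $R_i\Phi_p=p\,\Phi_pR_i$. So on $V_0\otimes\mathbb Q_p$ it is determined by $\Phi_pe$.

Write $\zeta_p(3)=L_p(3,\omega^{-2})$ for the Kubota–Leopoldt value.

**Theorem B.** *Assume (I) or (II). There are $a_1,\dots,a_r\in\mathbb Q^\times\otimes\mathbb Q$, an element $\nu\in A_3$, and a Dirichlet character $\chi$ with $\chi^2=1$, such that the following hold.*

1. *For some $\lambda\in\mathbb C^\times$ and $\Gamma_\infty\in A\otimes\mathbb C$ we have $V_B=\lambda\,\Gamma_\infty^{-1}\bigoplus_j(2\pi i)^jA_je$, with*
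$$\Gamma_\infty\equiv\exp\Big(\sum_i\log(a_i)R_i+\zeta(3)\,\nu\Big)\pmod{A_{\ge5}}.$$
2. *For almost all $p$ we have $\Phi_pe=\chi(p)\,p^n\,\Gamma_p^{-1}e$, with $\Gamma_p\in A\otimes\mathbb Q_p$ and*
$$\Gamma_p\equiv\exp\Big((1-p^{-1})\sum_i\log_p(a_i)R_i+\zeta_p(3)\,\nu\Big)\pmod{A_{\ge5}}.$$
3. *If $n\le4$ and all $a_i=1$, then $V_B$, with its limit Hodge structure and Galois actions, is the twist by $\chi$ of the realization of a mixed Tate motive over $\mathbb Z$. After this twist it is crystalline and ordinary at every prime, including the primes of bad reduction of the family.*

*For $n\le4$ the congruences are equalities.*

In case (I) this has a concrete form. Let $\omega$ be a local generator of $F^n\mathcal H$. Its Picard–Fuchs equation has the standard solutions
$$y_j=\sum_{i\le j}F_i(t)\frac{(\log t)^{j-i}}{(j-i)!},\qquad F_i(0)=\delta_{i0}.$$
Following [BV], write the crystalline Frobenius structure as a differential operator $\mathsf A$ with
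$$\mathsf A\big(y_j(t^p)\big)=p^j\sum_{i\le j}\alpha_i\,y_{j-i}(t),\qquad\alpha_0=1.$$
Up to a root of unity, the canonical coordinate is $q=a_1t+O(t^2)$. The usual normalization of $t$ is $a_1=1$.

**Corollary C.** *In case (I) with $a_1=1$, there is $\rho\in\mathbb Q$ such that for almost all $p$*
$$\alpha_1=\alpha_2=0,\qquad\alpha_3=\rho\,\zeta_p(3),\qquad\alpha_4=0\ \text{ if } n\ge4.$$
*For $n=3$ the periods of $\omega$ over rational cycles are spanned, up to a common factor, by*
$$y_0,\qquad\frac{y_1}{2\pi i},\qquad\frac{y_2}{(2\pi i)^2},\qquad\frac{y_3+\rho\,\zeta(3)\,y_0}{(2\pi i)^3}.$$

For the mirror quintic, the known complex and $p$-adic computations both give $\rho=-40$, in agreement with the corollary.

**Scope.** The results concern geometric families, not abstract operators of Calabi–Yau type. For $n\ge5$ we do not determine the terms of degree at least $5$. We do not identify $\nu$ with a Chern class of a mirror, but Theorem B transfers any such identification from the complex side to the $p$-adic side.

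**Method.** The minimal model program shows that, modulo Tate twists of effective motives, $\Psi$ is built from the unit motive alone (§3). The same holds for its dual. What remains of $N^{n-3}$ is then governed by divisor classes, which cohomology detects (§4). This is why no conservativity conjecture is needed.

## 2. Conventions

Motives have rational coefficients, and $\mathrm{DM}(k)$ is the category of compact motives over $k$. For $u:Z\to\operatorname{Spec}k$ put $h(Z)=u_*\mathbf 1$. We write $\langle\cdots\rangle$ for the thick subcategory generated by some objects.

A motive is *mixed Tate* if it lies in $\langle\mathbf 1(j):j\in\mathbb Z\rangle$. It is *mixed Artin–Tate* if it lies in $\langle h(\operatorname{Spec}k')(j)\rangle$, with $k'/k$ finite. Recall that a morphism vanishes in the Verdier quotient by a thick subcategory exactly when it factors through an object of that subcategory.

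Let $i:0\to C$ and $j:C\setminus0\to C$ be the inclusions. The limit motive is Ayoub's unipotent nearby cycle motive
$$\Psi=i^*j_*(f_*\mathbf 1\otimes t^*\mathcal Log).$$
We use two facts about it.

**(N1)** [Ay, §§10–11]. The motive $\Psi$ is compact, and there is a distinguished triangle
$$B\to\Psi\xrightarrow{N}\Psi(-1),\qquad B=i^*j_*f_*\mathbf 1.$$
Relative correspondences act on $\Psi$ and commute with $N$.

**(N2)** [Ay, IM, Tu]. The Hodge and $\ell$-adic realizations commute with the six operations and are compatible with each other. Hence $H^m(\Psi)=H^m_{\lim}$ is the unipotent part of the cohomology of the nearby fibre. It carries the limit mixed Hodge structure and the Galois action attached to the tangential base point $\partial/\partial t$. Up to sign, $N$ realizes to the logarithm of monodromy.

## 3. The special fibre

In this section $k$ is algebraically closed. Put
$$\mathcal D=\langle h(P)(-1):P\text{ smooth projective}\rangle,\qquad\mathcal E=\langle\mathbf 1,\mathcal D\rangle.$$
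The projective bundle formula gives $\mathcal E(-1)\subset\mathcal D\subset\mathcal E$.

The first lemma is the Bloch–Srinivas argument, in the form used for birational motives [KS].

**Lemma 3.1.** *Let $g:P\to T$ be a surjective morphism of smooth projective varieties with rationally connected geometric generic fibre. Then $g^*:h(T)\to h(P)$ is an isomorphism in $\mathrm{DM}(k)/\mathcal D$.*

*Proof.* A correspondence from $P$ to $P'$ restricts to a zero-cycle on $P'_{k(P)}$. Suppose this zero-cycle is rationally trivial. Then the correspondence is supported on $D\times P'$ for a divisor $D\subset P$. The induced map $h(P')\to h(P)$ factors through $h(\tilde D)(-1)[-2]$, where $\tilde D$ is a resolution of $D$. So it vanishes modulo $\mathcal D$.

Choose a subvariety of $P$ that is generically finite of degree $d$ over $T$. Dividing its class by $d$ gives a correspondence $s$ from $T$ to $P$ with $g\circ s=\mathrm{id}$. At the generic point of $P$, both $s\circ g$ and $\mathrm{id}_P$ give zero-cycles of degree one on the generic fibre of $g$, extended to $k(P)$. By rational connectedness they are rationally equivalent with $\mathbb Q$-coefficients. So $s\circ g=\mathrm{id}$ modulo $\mathcal D$. ∎

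In particular, birational morphisms are isomorphisms modulo $\mathcal D$, and $h(P)\in\mathcal E$ if $P$ is rationally connected.

The next proposition lifts the collapsing of dual complexes in [dFKX, NX] to motives.

**Proposition 3.2.** *Let $\mathcal X\to C$ be a projective semistable model of a maximal degeneration, with special fibre $Y$. Then $h(Y)\in\mathcal E$.*

*Proof.* The *strata* of $Y$ are the irreducible components of the intersections of its components. They are the cells of the dual complex $\Sigma$.

The strata in a subcomplex $\Sigma'\subset\Sigma$, with the alternating sums of inclusions, form a bounded complex of smooth projective varieties. Let $h(\Sigma')$ be the dual of its Voevodsky motive. Then $h(\Sigma')\in\langle h(Z):Z\in\Sigma'\rangle$, and $h(\Sigma)=h(Y)$ by descent for closed covers.

*Step 1: the minimal model program.* The geometric generic fibre has a good minimal model. Hence so does $\mathcal X$ over $C$, and the minimal model program with scaling terminates [HX, Theorem 2.12, Corollary 2.9]. Since $Y$ is a fibre, this is also a $(K_{\mathcal X}+Y)$-program. We obtain $\mathbb Q$-factorial dlt pairs
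$$(\mathcal X,Y)=(\mathcal X_0,Y_0)\dashrightarrow\cdots\dashrightarrow(\mathcal X_m,Y_m),\qquad K_{\mathcal X_m}+Y_m\sim_{\mathbb Q,C}0.$$
Each stratum of $Y_s$ is normal, is a connected component of the intersection defining it, and carries a dlt boundary satisfying adjunction [Ko, §4.2].

Let $\gamma$ be the extremal contraction of $\mathcal X_s$. Call a stratum *contracted* if it lies in the exceptional locus of $\gamma$. The strata of $Y_{s+1}$ are the birational transforms of the other strata [dFKX, Lemma 16]. So the dual complexes form a chain $\Sigma=\Sigma_0\supset\dots\supset\Sigma_m$. The map $\mathcal X\dashrightarrow\mathcal X_s$ is an isomorphism at the generic point of each $Z\in\Sigma_s$. Write $Z_s$ for the transform of $Z$.

*Step 2: the map $h(\Sigma_s)\to h(\Sigma_{s+1})$ is an isomorphism modulo $\mathcal D$.* Let $\xi$ be the ray contracted by $\gamma$.

Suppose first that every component of $Y_s$ has degree zero on $\xi$. Then every component is the pullback of an effective $\mathbb Q$-Cartier divisor. Let $Z_s$ be a stratum of codimension $c$ in $\mathcal X_s$. As $\gamma$ has connected fibres, $Z_s=\gamma^{-1}\gamma(Z_s)$, and $\gamma(Z_s)$ is a component of an intersection of $c$ such divisors. Hence $\dim\gamma(Z_s)\ge\dim Z_s$. By Zariski's main theorem $Z_s$ is not contracted. Thus $\Sigma_{s+1}=\Sigma_s$.

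Otherwise, since $Y_s\cdot\xi=0$, some component $D$ has $D\cdot\xi>0$. In this case [dFKX, Theorem 19 and its proof] gives the following:

* the contracted strata come in pairs $(Z_s,Z_s^-)$, with $Z_s\not\subset D$ and $Z_s^-=Z_s\cap D$;
* $Z_s^-$ dominates $\gamma(Z_s)$;
* $\Sigma_s$ collapses to $\Sigma_{s+1}$.

Filter the contracted pairs by $\dim Z$. The cone of $h(\Sigma_s)\to h(\Sigma_{s+1})$ is then an iterated extension of shifts of the cones of $h(Z)\to h(Z^-)$. We show that these cones lie in $\mathcal D$.

Let $Z_s\to T$ be the Stein factorization of $\gamma|_{Z_s}$. Let $F$ and $F^-$ be the geometric generic fibres of $Z_s\to T$ and $Z_s^-\to T$. By adjunction there is a dlt pair $(F,\Delta)$ with $-(K_F+\Delta)$ ample. The divisor $F^-$ is nonempty and normal, lies in $\lfloor\Delta\rfloor$, and is the support of the ample divisor $D|_F$.

If $\dim F\ge2$, ampleness makes $F^-$ connected, hence irreducible. If $\dim F=1$, the inequality $\deg(K_F+\Delta)<0$ makes $F^-$ a single point. By adjunction again, $F^-$ is dlt log Fano. A dlt log Fano pair can be perturbed to a klt one, so $F$ and $F^-$ are both rationally connected [Zh].

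Let $\tilde T$ be a resolution of $T$. The rational map $Z\dashrightarrow\tilde T$ is defined at the generic point of $Z^-$. Resolve it by a modification $\tilde Z\to Z$ that is an isomorphism at that point. Let $\tilde Z^-$ resolve the strict transform of $Z^-$. Lemma 3.1 applies to the four maps
$$\tilde Z\to Z,\qquad\tilde Z^-\to Z^-,\qquad\tilde Z\to\tilde T,\qquad\tilde Z^-\to\tilde T.$$
Hence $h(Z)\to h(Z^-)$ is an isomorphism modulo $\mathcal D$.

*Step 3: the strata in $\Sigma_m$ are rationally connected.* Since $N^n\ne0$, we have $H^n(\Sigma,\mathbb Q)=W_0H^n_{\lim}\ne0$. As $\Sigma$ collapses to $\Sigma_m$, some stratum of $Y_m$ is a point. The minimal strata of $Y_m$ are birational to one another [Ko, Theorem 4.40]. So every stratum of $Y_m$ is a dlt log Calabi–Yau pair with a zero-dimensional log canonical centre.

On a dlt log Calabi–Yau pair, every log canonical centre dominates the base of the maximal rationally connected fibration [KX, §18 and Proposition 19]. That base is therefore a point.

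Lemma 3.1 now gives $h(\Sigma_m)\in\mathcal E$, and Step 2 gives $h(Y)\in\mathcal E$. ∎

**Proposition 3.3.** *For a maximal degeneration, $\Psi\in\mathcal E$ and $\Psi^\vee(-n)\in\mathcal E$.*

*Proof.* Put $\mathbb DM=M^\vee(-n-1)$. We first show that $B$ and $\mathbb DB$ lie in $\mathcal E$.

A base change $t=s^d$ replaces $B$ by a motive containing it as a direct summand. So for this claim we may assume that there is a projective semistable model. Localization and purity give a triangle
$$\mathbb Dh(Y)[-2n-2]\to h(Y)\to B.$$
For a stratum $Z$, the motive $\mathbb Dh(Z)$ is a shift of $h(Z)(\dim Z-n-1)$, which lies in $\mathcal D$. Hence $\mathbb Dh(Y)\in\mathcal D$. With Proposition 3.2, this proves the claim.

Motivic cohomology vanishes in negative weights, and $\Psi$ is compact. Hence $\operatorname{Hom}(\Psi,\Psi(-m))=0$ for large $m$, so $N^m=0$. The fibre of $N^m$ is then $\Psi\oplus\Psi(-m)[-1]$. By (N1), it is also an iterated extension of $B,B(-1),\dots,B(1-m)$.

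The first summand gives $\Psi\in\mathcal E$. The second gives $\Psi\in\langle B(1),\dots,B(m)\rangle$. Therefore
$$\Psi^\vee(-n)\in\langle\mathbb DB,\dots,(\mathbb DB)(1-m)\rangle\subset\mathcal E.\qquad∎$$

## 4. Proof of Theorem A

Let $k\subset\mathbb C$ still be algebraically closed. For a smooth connected projective variety $P$, Murre's Picard projector [Sc, §4] gives a decomposition
$$h(P)=\mathbf 1\oplus\tilde h(P),\qquad\tilde h(P)=h^1(P)\oplus h^{\ge2}(P).$$
The summands realize to $H^0$, $H^1$ and $H^{\ge2}$. The motive $h^1(P)$ is a summand of the motive of a curve, and $h^1(P)^\vee(-1)[-2]\cong h^1(P)$. The summands of the motives $h^1(P)$ form a semisimple category, equivalent to that of abelian varieties up to isogeny. Put
$$\mathcal A=\langle h^1(P)(-1)\rangle,\qquad\mathcal N=\langle h^{\ge2}(P)(-1)\rangle.$$

The following lemma is in the spirit of the motivic Albanese functor [BK].

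**Lemma 4.1.** *Let $\varphi:M'\to M$ be a morphism with $M\in\mathcal E$ and $M'^\vee(-3)\in\mathcal E$. Then $\varphi$ factors through an object of $\langle\mathbf 1(j),\mathcal A\rangle$. If $\varphi$ induces zero on $\mathrm{gr}^W_3H^*$, then it factors through a mixed Tate motive.*

*Proof.* The group
$$\operatorname{Hom}\big(\tilde h(P)^\vee(-1),\ \tilde h(P')[m]\big)\tag{4.1}$$
is a summand of the motivic cohomology group $H^m(P\times P',\mathbb Q(1))$. It vanishes for $m\neq2$. For $m=2$ it equals
$$\big(\operatorname{Pic}(P\times P')/(\operatorname{Pic}P\oplus\operatorname{Pic}P')\big)_{\mathbb Q},$$
which injects into $H^1(P)\otimes H^1(P')(1)$. This has two consequences.

* Every component of (4.1) involving $h^{\ge2}(P)$ or $h^{\ge2}(P')$ vanishes. Writing $\mathcal N'=\mathcal N^\vee(-3)$, we get
$$\operatorname{Hom}(\mathcal A,\mathcal N)=\operatorname{Hom}(\mathcal N',\mathcal A)=\operatorname{Hom}(\mathcal N',\mathcal N)=0.$$
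* There are no morphisms of nonzero degree between the motives $h^1(P)$. By semisimplicity, every object of $\mathcal A$ is a sum of shifts of summands of the generators. So the Betti realization is faithful on $\mathcal A$.

Let $\mathcal T=\langle\mathbf 1,\mathbf 1(-1)\rangle$. The motives $\tilde h(P)$ have no motivic cohomology in weights $\le0$. Hence $\operatorname{Hom}(\mathcal T,\mathcal A)=\operatorname{Hom}(\mathcal T,\mathcal N)=0$.

Thus $\mathcal T,\mathcal A,\mathcal N$ are semiorthogonal and generate $\mathcal E$. So there are a morphism $M\to M_1$ with mixed Tate cone and a triangle
$$J\to M_1\to K,\qquad J\in\mathcal A,\quad K\in\mathcal N.$$
Apply this to $M'^\vee(-3)$ and dualize, using $\mathcal A^\vee(-3)=\mathcal A$. We obtain a morphism $M_1'\to M'$ with mixed Tate cone and a triangle
$$K'\to M_1'\to J',\qquad K'\in\mathcal N',\quad J'\in\mathcal A.$$

Let $\psi:M_1'\to M_1$ be the composite with $\varphi$. Since $\operatorname{Hom}(K',M_1)=0$ and $\operatorname{Hom}(J',K)=0$, it factors as
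$$M_1'\to J'\xrightarrow{\ \bar\psi\ }J\to M_1.$$
Modulo mixed Tate motives, $\varphi$ is isomorphic to $\psi$. So $\varphi$ vanishes modulo $\langle\mathbf 1(j),\mathcal A\rangle$, which is the first assertion.

The realization of $K$ has weights $\ge4$, that of $K'$ has weights $\le2$, and mixed Tate motives have even weights. So $\bar\psi$ and $\varphi$ induce the same map on $\mathrm{gr}^W_3H^*$. If that map is zero, then $\bar\psi=0$ by faithfulness. Then $\varphi$ vanishes modulo mixed Tate motives. ∎

**Proof of Theorem A.** A factorization over $\bar k$ is defined over a finite extension $u:\operatorname{Spec}k'\to\operatorname{Spec}k$. The identity functor is a direct summand of $u_*u^*$, and $u_*$ sends mixed Tate motives to mixed Artin–Tate motives and motives of curves to motives of curves. So it suffices to construct the factorizations over $\bar k$.

By Proposition 3.3, Lemma 4.1 applies to
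$$\varphi=\pi N^{n-3}:\Psi(n-3)\to\Psi.$$
In weight $3$ it induces maps $\mathrm{gr}^W_{2n-3}H^m_{\lim}(n-3)\to\mathrm{gr}^W_3H^m_{\lim}$. We check that they all vanish. Note that $\mathrm{gr}^W_1H^*_{\lim}=0$, because $\Psi\in\mathcal E$.

* For $m\le n-2$, the source is zero, since the weights of $H^m_{\lim}$ are at most $2m$.
* For $m=n-1$, the operator $N^{n-2}$ identifies the source with a twist of $\mathrm{gr}^W_1H^{n-1}_{\lim}=0$.
* For $m=n$, the map vanishes by the hypothesis on $\pi$.
* For $m=n+1$, hard Lefschetz identifies the target with $\mathrm{gr}^W_1H^{n-1}_{\lim}(-1)=0$.
* For $m\ge n+2$, the target is zero, since the weights are at least $2m-2n$.

This proves (2).

For (1), take $n=3$ and $\varphi=\mathrm{id}$. If the identity of $\Psi$ factors through an object, then $\Psi$ is a summand of that object. So the first assertion of Lemma 4.1 gives the statement about curves, and (2) shows that $\Psi$ is mixed Artin–Tate when $\mathrm{gr}^W_3H^3_{\lim}=0$. Conversely, a mixed Artin–Tate motive has Hodge–Tate cohomology, and a Hodge–Tate structure has $\mathrm{gr}^W_3=0$. ∎

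## 5. Realizations and periods

Let $\mathrm{MAT}$ be the Tannakian category of mixed Artin–Tate motives over $\mathbb Q$. It is the heart of a $t$-structure on the corresponding triangulated category, for which the realizations are exact [DG, §§1–2].

Let $\mathrm{Real}$ be the Tannakian category of rational mixed Hodge structures $H$ equipped with a continuous action of $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$ on each $H\otimes\mathbb Q_p$. The following lemma is standard; compare [DG, §2].

**Lemma 5.1.** *The realization $\mathrm{MAT}\to\mathrm{Real}$ is fully faithful, and its image is closed under subquotients.*

*Proof.* The simple objects are Tate twists of irreducible Artin motives. Their realizations are simple and have the same Hom groups.

A nonzero $\operatorname{Ext}^1$ between simple objects is a summand of a sum of groups $K_{2j-1}(k')_{\mathbb Q}$, with $k'$ a number field and $j\ge1$. On such a group the Hodge realization is the regulator
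$$K_{2j-1}(k')_{\mathbb Q}\to\bigoplus_{k'\hookrightarrow\mathbb C}\mathbb C/(2\pi i)^j\mathbb Q.$$
This is injective: for $j=1$ it is the logarithm, and for $j\ge2$ injectivity is the theorem of Borel and Beilinson. By induction on length and the five lemma, the realization is bijective on all Hom groups and injective on all $\operatorname{Ext}^1$ groups.

A simple subobject of the realization of $M$ is the realization of a composition factor of $M$. By fullness it comes from a subobject of $M$. Induction on length finishes the proof. ∎

### Periods of extensions

For $j\geq1$, an extension of $\mathbb Q(0)$ by $\mathbb Q(j)$ is the same as a torsor under $\mathbb Q(j)$, namely the torsor of lifts of $1$. Its Hodge realization has a unique point $x_F$ in $F^0$. For a rational point $x_B$, set
$$\mathrm{per}_\infty=x_F-x_B\in\mathbb C/(2\pi i)^j\mathbb Q.$$
If the extension is crystalline at $p$, then its $D_{\rm cris}$ also has a unique point $x_F$ in $F^0$. Set
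$$\mathrm{per}_p=x_F-\Phi x_F\in\mathbb Q_p.$$
We use the following known values, from Borel's theorem and [Co, De, DG, Ya].

**(P1)** $\operatorname{Ext}^1_{\rm MAT}(\mathbf 1,\mathbf 1(1))=\mathbb Q^\times\otimes\mathbb Q$. The class of $a$ has $\mathrm{per}_\infty=\log a$. If $a$ is a unit at $p$, it has $\mathrm{per}_p=(1-p^{-1})\log_pa$.

**(P3)** $\operatorname{Ext}^1_{\rm MAT}(\mathbf 1,\mathbf 1(3))=K_5(\mathbb Q)_{\mathbb Q}$ is spanned by one class $z$, a mixed Tate motive over $\mathbb Z$. It is crystalline at every $p$, with $\mathrm{per}_\infty=\zeta(3)$ and $\mathrm{per}_p=\zeta_p(3)$.

### The limit Frobenius

We first check that $\Phi_p$ is defined. After a base change $t_i\mapsto t_i^d$, the family has semistable reduction at the generic points of the boundary. These models spread out over almost all primes. By logarithmic crystalline cohomology, Frobenius has no pole along the boundary divisors. Since the base is smooth, Hartogs' theorem, applied modulo each power of $p$, shows that Frobenius is regular at $0$.

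**Lemma 5.2.** *Let $r=1$. For almost all $p$, the representation $H^n_{\lim}\otimes\mathbb Q_p$ is crystalline at $p$. There is an isomorphism of filtered $\varphi$-modules*
$$D_{\rm cris}(H^n_{\lim}\otimes\mathbb Q_p)\cong(H_0\otimes\mathbb Q_p,\Phi_p,F)$$
*taking $N$ to $\pm R_1$, with a sign that depends only on conventions.*

*Proof.* We specialize Faltings' comparison theorem to a tangential base point, as in [Ol]. A base change $t=s^d$ only multiplies $N$ and $R_1$ by $d$. So we may assume that there is a semistable model, which spreads out over almost all $p$. Its logarithmic de Rham cohomology is $\mathcal H$.

Let $\Lambda$ be the $p$-adic completion of the ring of a small affine neighbourhood of $0$. Let $\bar\Lambda$ be its normalization in the maximal extension étale over $\Lambda[1/pt]$. Let $t^\flat$ be a system of $p$-power roots of $t$. For large $p$, [Fa, Theorem 6.2] gives an isomorphism
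$$H^n_{\text{ét}}\otimes B_{\rm cris}(\bar\Lambda)\cong\mathcal H\otimes_{\Lambda,\ t\mapsto[t^\flat]}B_{\rm cris}(\bar\Lambda)$$
compatible with Frobenius, filtrations and Galois actions. A Galois element $g$ acts on the right through $B_{\rm cris}(\bar\Lambda)$ and the Taylor operator $\exp\big(\log(g[t^\flat]/[t^\flat])\,\nabla_{t\,d/dt}\big)$.

The tangential base point is given by a Puiseux expansion $\bar\Lambda\to\bigcup_m\bar{\mathbb Q}_p[[t^{1/m}]]$. The group $\operatorname{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$ acts on the coefficients, and the local monodromy acts on the $t^{1/m}$. The constant term $\bar\Lambda\to\bar{\mathbb Z}_p$ is equivariant for both actions. It induces a map $B_{\rm cris}(\bar\Lambda)\to B_{\rm cris}$ killing $[t^\flat]$. Base change along this map gives
$$H^n_{\lim}\otimes B_{\rm cris}\cong H_0\otimes B_{\rm cris}.$$
The Galois group fixes $t^\flat$, so it acts trivially on $H_0$. A generator of the local monodromy multiplies $t^\flat$ by a system $\epsilon$ of roots of unity, so it acts by $\exp(\log[\epsilon]\,R_1)$. Taking Galois invariants proves the lemma. ∎

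## 6. Proof of Theorem B

### Step 1: the limit as an object of Real

The space $\mathrm{gr}^W_{2n}H^n_{\lim}$ is nonzero and of type $(n,n)$, and $h^{n,0}\le1$. So $e$ spans this space, and $(\sum R_i)^n$ has rank one. Since the $R_i$ have type $(-1,-1)$, the space $A_je$ has type $(n-j,n-j)$.

In case (II), put $V=H^3_{\lim}$. This object of $\mathrm{Real}$ is also the limit along every curve $t_i=s^{m_i}$ with $m_i>0$. The weight filtration is independent of the $m_i$ by the theorem of Cattani and Kaplan.

In case (I), let $\mathbb V\subset R^nf_*\mathbb C$ be the local system generated by the holomorphic form. It has rank $n+1$, and $N$ acts on it with a single Jordan block. By Deligne's semisimplicity theorem it is irreducible, and $N^n$ vanishes on its complement. Thus $\mathbb V$ is the unique irreducible subsystem on which $N^n\ne0$.

This characterization shows that $\mathbb V$ and its complement are defined over $\mathbb Q$, are orthogonal subvariations of Hodge structure, and are Galois stable. Let $V$ be the limit of $\mathbb V$. It is a direct summand of $H^n_{\lim}$ in $\mathrm{Real}$.

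In both cases the underlying rational space of $V$ is $V_B$. The monodromy logarithms are morphisms $N_i:V\to V(-1)$, and we choose their sign so that their Hodge realizations are the $R_i$. After trivializing the Betti space of $\mathbb Q(1)$, they make $V_B$ a free $A$-module of rank one. Cup product gives a perfect $(-1)^n$-symmetric pairing $Q:V\otimes V\to\mathbb Q(-n)$ for which the $N_i$ are skew.

### Step 2: the quotient $\bar V=V/A_{\ge4}V$ is motivic

In case (II), Theorem A(1) for the diagonal curve shows that $\bar V=V$ comes from $\mathrm{MAT}$.

In case (I), $\pi$ is horizontal and fixes the holomorphic form, so it is the identity on $V$. Hence $N^{n-3}$ embeds $\bar V(n-3)$ in the image of $\pi N^{n-3}$. By Theorem A(2), that image is a subquotient of the realization of an object of $\mathrm{MAT}$. By Lemma 5.1, $\bar V$ comes from $\mathrm{MAT}$.

In particular $\mathrm{gr}^W_{2n}V=\chi(-n)$ for an Artin motive $\chi$ of rank one. This is a character with $\chi^2=1$.

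### Step 3: extension classes

Let $G$ be the Tannakian group of $\mathrm{Real}$ for the Betti fibre functor, and let $\varepsilon$ be its character on $\mathbb Q(1)$. For $x\in A_j$ we have $gxg^{-1}=\varepsilon(g)^jx$. Choose an $A$-generator $v$ of $V_B$ and write
$$gv=\chi(g)\,\varepsilon(g)^{-n}\exp\big(c(g)\big)\,v,\qquad c=\sum_{j\ge1}c_j,\quad c_j(g)\in A_j.$$
Because $A$ is commutative, $c_j(gg')=c_j(g)+\varepsilon(g)^jc_j(g')$. Changing $v$ changes $c_j$ by a coboundary. We obtain classes
$$[c_j]\in A_j\otimes\operatorname{Ext}^1_{\rm Real}(\mathbb Q(0),\mathbb Q(j)).$$

*The even classes vanish.* Let $x\mapsto\bar x$ be the involution of $A$ that acts by $(-1)^j$ on $A_j$. Put $\ell(x)=Q(v,x_nv)$, where $x_n$ is the component of $x$ in $A_n$. The pairing $(x,y)\mapsto\ell(\bar xy)$ is the one induced by $Q$ on $\mathrm{gr}^WV$, so it is perfect.

Hence $Q(v,xv)=\ell(ux)$ for a unique $u\in1+A_{\ge1}$. The symmetry of $Q$ gives $u=\bar u$. Replacing $v$ by $u^{-1/2}v$, we may assume $Q(xv,yv)=\ell(\bar xy)$.

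For $x\in A_j$ with $j<n$ we now have $Q(v,xv)=0$, hence $Q(gv,gxv)=0$. This says $\ell(\exp(c+\bar c)\,x)=0$. So $\exp(c+\bar c)$ has no component of positive degree. Thus $c_j=0$ for even $j$.

*The classes $[c_1]$ and $[c_3]$ are motivic.* The cocycles $c_1$ and $c_3$ are determined by the action of $G$ on $\bar V$ and on $\mathbb Q(1)$. By Step 2 and Lemma 5.1, they factor through the quotient of $G$ that is the Tannakian group of $\mathrm{MAT}$. By (P1) and (P3),
$$[c_1]=\sum_iR_i\otimes a_i,\qquad[c_2]=0,\qquad[c_3]=\nu\otimes z,\qquad[c_4]=0\tag{6.1}$$
for some $a_i\in\mathbb Q^\times\otimes\mathbb Q$ and $\nu\in A_3$.

If $n\le4$ and all $a_i=1$, then (6.1) shows that $V\otimes\chi$ is a direct sum of Tate objects and Tate twists of $z$. This proves (3).

### Step 4: complex periods

In $V\otimes\chi(n)$, consider the affine space $\mathcal P=v+A_{\ge1}v$ of lifts of the generator of the top graded piece $\mathbb Q(0)$. The vector group $\bigoplus_{j\ge1}A_j(j)$ acts simply transitively on $\mathcal P$ through the exponential. This makes $\mathcal P$ a torsor in $\mathrm{Real}$ with class $\sum[c_j]$.

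In the Hodge realization, $v$ is a rational point of $\mathcal P$, and the point in $F^0$ is $\lambda e$ for some $\lambda\in\mathbb C^\times$. Therefore $\lambda e=\Gamma_\infty v$, where $\log\Gamma_\infty$ represents $\sum\mathrm{per}_\infty[c_j]$. Changing $v$ realizes any choice of representative. Since $V_B=\bigoplus_j(2\pi i)^jA_jv$ inside $V_0\otimes\mathbb C$, formula (6.1) with (P1) and (P3) proves (1).

### Step 5: Frobenius

For almost all $p$, Lemma 5.2 shows that $V\otimes\mathbb Q_p$ is crystalline. Apply the exact tensor functor $D_{\rm cris}$ to $\mathcal P$. If $e'$ spans $F^nD_{\rm cris}(V\otimes\mathbb Q_p)$, we obtain
$$\Phi e'=\chi(p)\,p^n\exp\Big(-\sum_j\mathrm{per}_p[c_j]\Big)e'.\tag{6.2}$$
Here $A$ acts through the $N_i$. We must transfer (6.2) to $H_0$. Suppose for the moment that the sign in Lemma 5.2 is $+$.

In case (I), Lemma 5.2 identifies $D_{\rm cris}(V\otimes\mathbb Q_p)$ with a filtered, $R_1$-stable direct summand of $H_0\otimes\mathbb Q_p$. Its complement is killed by $R_1^n$, so the summand contains $e$. By dimension it equals $V_0\otimes\mathbb Q_p$, and (6.2) transfers directly.

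In case (II), write $\Phi_pe=\sum\beta_je$ and $\Phi e'=\sum\beta_j'e'$ with $\beta_j,\beta'_j\in A_j\otimes\mathbb Q_p$. Apply Lemma 5.2 to the curve $t_i=s^{m_i}$, which is compatible with the Frobenius lifts. The resulting isomorphism respects $\Phi$ and $F$, and takes $\sum m_iN_i$ to $R_m=\sum m_iR_i$. It therefore respects $W$ and the grading. Since $A_3$ is spanned by $R_m^3$, it follows that
$$R_m^{3-j}\beta_j=R_m^{3-j}\beta_j'.$$
Finitely many of the elements $R_m^{3-j}$ span $A_{3-j}$, and the pairing $A_j\times A_{3-j}\to A_3$ is perfect. So $\beta_j=\beta'_j$ for almost all $p$.

In both cases, (6.1) and (6.2) with (P1) and (P3) now give (2).

It remains to check the sign. The opposite sign would negate the whole exponent in (2), since that exponent has only terms of odd degree. Replace every $t_i$ by $t_i/2$. By the definition of $V_B$, this multiplies $\Gamma_\infty$ by $\exp(\log2\cdot\sum R_i)$, so it doubles the $a_i$. By Taylor's formula for a change of Frobenius lift, it multiplies $\Gamma_p$ by $\exp\big((1-p^{-1})\log_p2\cdot\sum R_i\big)$. This agrees with (2) as stated and excludes the opposite sign. ∎

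### Proof of Corollary C

Write $R=R_1$ and $\nu=\rho R^3$, and normalize $\omega(0)=e$. In the trivialization of §1.3,
$$\exp(R\log t)\,\omega=\sum_jy_jR^je.$$
By Theorem B(1), the coordinates of $\omega$ in a rational flat basis are the coefficients of $\lambda^{-1}\Gamma_\infty\sum y_jR^je$ in the basis $(2\pi i)^jR^je$. For $n=3$ and $a_1=1$ we have $\Gamma_\infty=1+\rho\,\zeta(3)R^3$, which gives the stated periods.

Let $\sigma(t)=t^p$. Frobenius is horizontal and regular at $0$, so it is constant in this trivialization. The operator $\mathsf A$ is defined by $\chi(p)p^n\Phi^{-1}\omega=\mathsf A(\sigma^*\omega)$. On $V_0\otimes\mathbb Q_p$, the map $\chi(p)p^n\Phi_p^{-1}$ is multiplication by $\Gamma_p$, followed by multiplication by $p^j$ on $A_je$. Hence $\Gamma_p=\sum\alpha_jR^j$, and Theorem B(2) gives the stated values. ∎
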